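# The locally univalent Bloch constant is strictly smaller than Landau's constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The locally univalent Bloch constant $B_\infty$ and Landau's constant $L$ satisfy $B_\infty\le L$, and they have had the same best known upper and lower bounds. We prove that $B_\infty<L$. The proof does not identify either constant. It uses the first global term in the boundary expansion for Liouville's equation as an obstruction to extremality. We also show that none of Minda's triangle maps is extremal for the Bloch constants with higher branching.

## 1. Introduction

Let $\mathbb D$ be the unit disc and $\mathbb T$ its boundary. For a nonconstant holomorphic function $f$ on $\mathbb D$, let $\ell(f)$ be the supremum of the radii of discs contained in $f(\mathbb D)$. Let $b(f)$ be the supremum of the radii of discs on which $f$ has a holomorphic inverse branch. Write $f\in\mathcal F_m$ if all zeros of $f'$ have multiplicity at least $m$, and $f\in\mathcal F_\infty$ if $f'$ has no zeros. Put
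$$
L=\inf\{\ell(f):f'(0)=1\},\qquad B_m=\inf\{b(f):f\in\mathcal F_m,\ f'(0)=1\}.
$$
Then $L$ is Landau's constant [La], $B_1$ is Bloch's constant, and $B_\infty$ is the locally univalent Bloch constant. The intermediate constants were studied by Minda [Mi]. By Möbius invariance,
$$
(1-|z|^2)|f'(z)|\le \frac{\ell(f)}{L},\qquad (1-|z|^2)|f'(z)|\le \frac{b(f)}{B_m}\quad\text{if } f\in\mathcal F_m. \tag{1}
$$

### Previous results

If $\mathcal U$ is the corresponding constant for univalent functions, then
$$B_1<B_\infty\le L<\mathcal U.$$
The two strict inequalities follow from classical numerical bounds. To my knowledge, it has remained open whether the middle one is strict.

Ahlfors [Ah] proved $L\ge 1/2$, and Pommerenke [P1] proved $B_\infty>1/2$. After improvements by Yanagihara [Ya] and Chen–Shiba [CS], the best bounds are
$$
0.51<B_\infty\le L\le L_{\rm hex}:=\frac{\Gamma(1/3)\Gamma(5/6)}{\Gamma(1/6)}=0.5432589\ldots
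$$
The lower bound is due to Wikström [Wi]. The upper bound is due to Rademacher [Ra], who conjectured that $L=L_{\rm hex}$. It comes from the universal covering of the complement of the hexagonal lattice.

For finite $m$, take a regular hyperbolic triangle centred at $0$ with angles $\pi/(3m+3)$. Map it conformally, vertices to vertices, onto an equilateral triangle of circumradius $1$, and continue by reflection. This gives $g_m\in\mathcal F_m$ with $b(g_m)=1$, and hence Minda's bound $B_m\le A_m:=1/|g_m'(0)|$. Ahlfors and Grunsky [AG] conjectured that $B_1=A_1$. Zhang [Zh] recently disproved this.

### New results

**Theorem 1.** $B_\infty<L$.

In particular, $B_\infty<L_{\rm hex}$, and no universal covering map of a plane domain is extremal for $B_\infty$. The lower bounds for $L$ in [P1, Ya, CS, Wi] are all lower bounds for $B_\infty$. Theorem 1 shows that no such bound can be sharp for $L$. We do not obtain a numerical value for the gap, and we do not decide Rademacher's conjecture.

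Call a domain $\Omega\ni0$ *extremal* if it contains no disc of radius greater than $1$ and its universal covering $f:(\mathbb D,0)\to(\Omega,0)$ has $|f'(0)|=1/L$.

**Theorem 2.** Extremal domains exist. For each of them, $f^{-1}(0)$ accumulates at every point of $\mathbb T$; that is, the covering group is of the first kind.

**Theorem 3.** $B_m<A_m$ for every finite $m$.

The case $m=1$ of Theorem 3 is Zhang's theorem.

### Method

Shen [Sh] studies Liouville's equation in the form $v\Delta v=|\nabla v|^2-1$, and the boundary expansion $v=d-\frac12\kappa d^2+c_3d^3+\cdots$. His key idea is that comparisons between solutions pass to the first global coefficient $c_3$. This coefficient is governed by a Schwarzian derivative, so its vanishing forces rigidity.

We use an infinitesimal form of this idea. Suppose an extremal Riemann surface can be deformed in two opposite directions without enlarging its unramified discs to first order. Under suitable hypotheses the variation of $c_3$ must then vanish, and the deformation is trivial (Proposition 5). Zhang's proof also uses a boundary expansion, applied to a shear of one strip of the Ahlfors–Grunsky surface. Proposition 5 is a general form of that mechanism, and Theorem 3 uses the same shear.

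Deforming a particular surface cannot prove Theorem 1, because the extremal domains are unknown. Their complements are not even assumed to be discrete. The main work is to prove Theorem 2 and then to construct a nontrivial deformation of the universal cover of an arbitrary extremal domain.

## 2. Flexes and the first global term

Let $f\in\mathcal F_m$ with $1\le m\le\infty$ and $b(f)\le1$. Give $\mathbb D$ the flat path metric $|f'||dz|$. A *field* is a complex-valued function $\xi$ that is Lipschitz for this metric. We denote its Lipschitz constant by $K$.

For real $s$ with $K|s|<1/2$, put $F_s=f+s\xi$. Its Beltrami coefficient is
$$
\mu_s=\frac{s\,\bar\partial\xi}{f'+s\,\partial\xi}=s\mu+O(s^2)\quad\text{in }L^\infty,\qquad \mu=\frac{\bar\partial\xi}{f'},\quad \|\mu\|_\infty\le K.
$$
Let $\phi_s$ be the quasiconformal self-map of $\mathbb D$ with coefficient $\mu_s$ that fixes $1,i,-1$, extended to the sphere by reflection. Then $f_s=F_s\circ\phi_s^{-1}$ is holomorphic on $\mathbb D$. By Ahlfors–Bers [AB],
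$$
\phi_s(z)=z+s\eta(z)+o(s) \tag{2}
$$
locally uniformly in $\mathbb C$, where $\eta$ is continuous and $\bar\partial\eta=\mu$ in $\mathbb D$.

Near any $z_0\in\mathbb D$ we have $|\xi(z)-\xi(z_0)|\le K|f(z)-f(z_0)|$. So $F_s$ and $f$ have the same local degrees, and $f_s\in\mathcal F_m$. We call $\xi$ a *flex* if
$$b(f_s)\le 1+O(s^2)\quad\text{as } s\to0,\text{ for both signs of }s.$$

A *simplex* is a set $\sigma\subset\mathbb D$ that $f$ maps homeomorphically onto a closed segment or triangle with its vertices removed. We require that, as $f(z)$ tends to a vertex, $z\in\sigma$ tends to a critical point or leaves every compact subset of $\mathbb D$. A field has limits at the vertices of $\sigma$, so $F_s$ has values there. Let $\rho_s(\sigma)$ be the radius of the smallest closed disc containing these values.

A field is *admissible* for a family of simplices if there are $C,s_0>0$ such that $\rho_s(\sigma)\le1+Cs^2$ for all $\sigma$ in the family and all $|s|\le s_0$.

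**Lemma 4.** If $\xi$ is admissible for a family of simplices covering the noncritical points, then $\xi$ is a flex.

*Proof.* Let $\psi$ be an inverse branch of $f_s$ on a disc of radius $r$, sending the centre to $\phi_s(x)$. Then $x$ is noncritical, so it lies in a simplex $\sigma$ of the family.

Write $f(x)=\sum t_jp_j$ as a convex combination of the vertices. Let $q_j$ be the corresponding values of $F_s$, and put $q=\sum t_jq_j$. Since $\sigma$ has diameter at most $2$, we have $|q-F_s(x)|\le2K|s|$. Therefore
$$
\sum t_j|q_j-F_s(x)|^2=\sum t_j|q_j-q|^2+|q-F_s(x)|^2\le\rho_s(\sigma)^2+4K^2s^2.
$$
So $|q_j-F_s(x)|\le1+C's^2$ for some $j$, with $C'$ independent of $x$.

Let $\gamma$ be the unit speed segment in $\sigma$ from $x$ towards that vertex. The velocity of $F_s\circ\gamma$ is within $K|s|<1/2$ of a fixed unit vector. Hence the distance of $F_s\circ\gamma$ from $F_s(x)$ is increasing.

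If $r>1+C's^2$, uniqueness of lifts gives $\phi_s\circ\gamma=\psi\circ F_s\circ\gamma$. Then $\gamma$ converges to a noncritical point of $\mathbb D$, which is impossible. ∎

**Proposition 5 (rigidity).** Suppose that
$$\mathcal C=\{z\in\mathbb D:(1-|z|^2)|f'(z)|=1/B_m\}$$
accumulates at every point of $\mathbb T$. Let $\xi$ be a flex that vanishes on $U\cap\mathbb D$, where $U$ is an open disc meeting $\mathbb T$. Then
$$
|\xi(z)|\le2K(1-|z|^2)|f'(z)|\qquad(z\in\mathbb D). \tag{3}
$$

*Proof.* Shrink $U$ so that it is symmetric with respect to $\mathbb T$. Then $\phi_s$ and $\eta$ are holomorphic on $U$.

Pass temporarily to the upper half-plane, with coordinate $z=x+iy$, so that $U$ is a disc centred on $\mathbb R$. In the upper half of $U$, the function $v_s=\operatorname{Im}\phi_s/|\phi_s'|$ solves $v\Delta v=|\nabla v|^2-1$. Its boundary expansion is
$$v_s=y+\tfrac13S(\phi_s)(x)\,y^3+O(y^5),$$
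where $S$ is the Schwarzian derivative. Since $\eta$ is real on $U\cap\mathbb R$, (2) and Taylor's formula give the variation of this expansion:
$$
\dot v:=\partial_sv_s|_{s=0}=\operatorname{Im}\eta-y\operatorname{Re}\eta'=\tfrac13\eta'''(x)\,y^3+O(y^5), \tag{4}
$$
locally uniformly in $x$.

Let $z\in\mathcal C\cap U$, so that $2y|f'(z)|=1/B_m$. Near $z$ we have $f=f_s\circ\phi_s$. Applying (1) to $f_s$ gives
$$
\frac{v_s(z)}{y}=2B_m\operatorname{Im}\phi_s(z)\,|f_s'(\phi_s(z))|\le b(f_s)\le1+O(s^2).
$$
Since $v_0=y$ and both signs of $s$ are allowed, $\dot v(z)=0$. Such points accumulate at every point of $U\cap\mathbb R$. By (4), $\eta'''=0$ there.

Thus $\eta$ agrees on $U$ with a polynomial $\eta_0$ of degree at most two. This property of a vector field is Möbius invariant, so we return to the disc and put $\tilde\eta=\eta-\eta_0$.

The function $\xi-f'\tilde\eta$ is holomorphic by Weyl's lemma, and it vanishes on $U\cap\mathbb D$. Hence
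$$\xi=f'\tilde\eta\quad\text{on }\mathbb D.$$
By (1), $|\xi(z)|\le|\xi(0)|+KB_m^{-1}\operatorname{artanh}|z|$. On $\mathcal C$ we therefore have $|\tilde\eta|=B_m(1-|z|^2)|\xi|\to0$ as $|z|\to1$. By continuity, $\tilde\eta=0$ on $\mathbb T$.

The Cauchy–Pompeiu formula now gives
$$|\tilde\eta(0)|\le\frac1\pi\int_{\mathbb D}\frac{|\mu|}{|z|}\,dA\le2K.$$
The same estimate applies to $(\tilde\eta\circ M)/M'$ for every automorphism $M$ of $\mathbb D$. Thus $|\tilde\eta(z)|\le2K(1-|z|^2)$, which is (3). ∎

**Proof of Theorem 3.** The map $g_m$ sends the hyperbolic tiles onto the tiles of an equilateral tiling of the plane. We may assume that this tiling has horizontal rows. Let $\gamma$ be a lift of the midline of one row.

The curve $\gamma$ is simple, and it is invariant under an orientation-preserving symmetry of the hyperbolic tiling of infinite order. The symmetry group is cocompact, so this symmetry is hyperbolic. Hence $\gamma$ is a crosscut at bounded hyperbolic distance from a geodesic.

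Set $\xi=0$ at the vertices on one side of $\gamma$ and $\xi=1$ at the others. Extend $\xi$ to each tile so that it is affine in the coordinate $g_m$. This defines a field that vanishes near an arc of $\mathbb T$.

On a tile not met by $\gamma$, the field is constant. On any other tile, it moves one vertex horizontally relative to the opposite, horizontal side. This direction is tangent to the circumcircle, so $\rho_s\le\sqrt{1+s^2}$. By Lemma 4, $\xi$ is a flex.

If $B_m=A_m$, then $\mathcal C$ contains all tile centres. By (3), $\xi$ vanishes at all critical points, that is, at all vertices. This is a contradiction. ∎

## 3. Extremal domains: proof of Theorem 2

Choose $f_n$ with $f_n(0)=0$, $\ell(f_n)\le1$ and $f_n'(0)\to1/L$. By (1), a subsequence converges locally uniformly. By Hurwitz's theorem, the image of the limit contains no disc of radius greater than $1$. Schwarz's lemma and (1) show that this image is extremal.

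From now on, $\Omega$ is any extremal domain and $f$ is its covering map. Put
$$
E=\mathbb C\setminus\Omega,\qquad d(c)=\operatorname{dist}(c,E)\le1,\qquad P(c)=\{p\in E:|c-p|=d(c)\}.
$$

The next lemma thins out $E$ at small cost. Its use of midpoints is Minty's parametrization of a monotone relation.

**Lemma 6.** Fix $R>0$. For small $\delta>0$ there is a closed set $E_\delta\subset E$ such that $\operatorname{dist}(\cdot,E_\delta)\le1+\delta$ on $\mathbb C$ and
$$N_\delta:=\#\bigl(E_\delta\cap D(0,R+2)\bigr)=o(1/\delta)\qquad(\delta\to0).$$

*Proof.* Put $\kappa=\delta^{1/4}$. Consider the midpoints $x=(c+p)/2$ with $|c|\le R+3$, $d(c)\ge1-\kappa$ and $p\in P(c)$. Choose a maximal $\sqrt\delta$-separated set of them, say $x_j=(c_j+p_j)/2$.

Since $d(x_j)=d(c_j)/2$, the disjoint discs $D(x_j,\sqrt\delta/2)$ lie in
$$\{|d-\tfrac12|\le\kappa\}\cap D(0,R+5).$$
The level set $\{d=\frac12\}$ has area zero, because $|\nabla d|=1$ almost everywhere in $\Omega$. So the area of the displayed set tends to zero, and there are $o(1/\delta)$ points $x_j$.

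Given $c,p,x$ as above, choose $j$ with $|x-x_j|\le\sqrt\delta$. Using $|c_j-p|\ge|c_j-p_j|$, we get
$$
|c-p_j|^2-|c-p|^2\le2\langle c-c_j,\,p-p_j\rangle\le2|x-x_j|^2\le2\delta.
$$
Hence $|c-p_j|\le1+\delta$.

Let $E_\delta$ be the union of three sets: the points $p_j$; a $\kappa$-net of $E\cap\overline D(0,R+4)$ with $O(\delta^{-1/2})$ points; and $E\setminus D(0,R+2)$. The second set handles points with $|c|\le R+3$ and $d(c)<1-\kappa$. The third handles points with $|c|>R+3$. ∎

Suppose that some point of $\mathbb T$ is not in the limit set of the covering group. Near that point the group acts freely and properly discontinuously. So $f$ is univalent in a one-sided neighbourhood of an arc.

Univalent functions have finite angular limits almost everywhere. Hence there are $R>0$, $r_0\in(0,1)$ and a set $J\subset\mathbb T$ of normalized measure $|J|>0$ such that
$$
f\text{ is injective and }|f|<R\quad\text{on }\{r\zeta:\zeta\in J,\ r_0\le r<1\}. \tag{5}
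$$
Take $E_\delta$ from Lemma 6, and let $\Omega_\delta$ be the component of its complement containing $\Omega$. It contains $D(0,R+2)\setminus E_\delta$. Let $\lambda|dw|$ be its hyperbolic metric of curvature $-1$. We estimate the hyperbolic area of $D(0,R)$ in two ways.

*Upper bound.* By (1) and Schwarz's lemma,
$$\frac{2L}{1+\delta}\le\lambda\le\frac2{\operatorname{dist}(\cdot,E_\delta)}.$$
So $u=\log\lambda$ satisfies $\int_{D(0,R+1)}|u|\,dA\le C(1+N_\delta)$, with $C$ independent of $\delta$.

In $D(0,R+2)$, the distribution $\Delta u$ equals $\lambda^2$ minus a mass $2\pi$ at each of the $N_\delta$ punctures. Test this against a fixed nonnegative cutoff supported in $D(0,R+1)$ and equal to $1$ on $D(0,R)$. We obtain
$$
\int_{D(0,R)}\lambda^2\,dA\le C'(1+N_\delta)=o(1/\delta). \tag{6}
$$

*Lower bound.* Write $f=g\circ\varphi$, where $g:(\mathbb D,0)\to(\Omega_\delta,0)$ is a universal covering, $\varphi(0)=0$ and $\varphi'(0)>0$. By (1) and the extremality of $\Omega$, we have $\varphi'(0)\ge1/(1+\delta)\ge1-\delta$.

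Put $\psi=\varphi/z$, so that $|\psi|\le1$. The nonnegative harmonic function $1-\operatorname{Re}\psi$ has mean at most $\delta$ on each circle $|z|=r$. If $r\le1-16\delta/|J|$, it follows that
$$1-\operatorname{Re}\psi(r\zeta)\le(1-r)/8$$
for all $\zeta$ outside a set of measure at most $|J|/2$. At these points,
$$
|\psi|\ge\tfrac78,\qquad|\psi'|\le\frac{1-|\psi|^2}{1-r^2}\le\tfrac14,\qquad|\varphi'|\ge\tfrac58,\qquad1-|\varphi|\le\tfrac98(1-r).
$$
Consequently
$$\lambda(f)|f'|=\frac{2|\varphi'|}{1-|\varphi|^2}\ge\frac1{2(1-r)}.$$
By (5), for small $\delta$,
$$
\int_{D(0,R)}\lambda^2\,dA\ge\int_{r_0}^{1-16\delta/|J|}\frac{\pi|J|\,r}{4(1-r)^2}\,dr\ge\frac{c_0}{\delta},
$$
with $c_0>0$ independent of $\delta$. This contradicts (6) and proves Theorem 2. ∎

## 4. A Delaunay decomposition

We need the classical Delaunay decomposition for a set $E$ that may not be discrete. The decomposition need not be locally finite, so we give the details.

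**Lemma 7.** $\Omega$ is a disjoint union of open segments (*edges*) and open triangles, together called *faces*, with these properties:

1. The vertices of each face lie in $P(c)$ for some $c\in\Omega$.
2. Every side of a triangle is an edge.
3. If some $P(c)$ has at least three points, then there is a triangle.

*Proof.* Given $w\in\Omega$, choose $c\in\mathbb C$ maximizing
$$\Phi(c)=d(c)^2-|c-w|^2=\min_{p\in E}\bigl(2\langle c,w-p\rangle+|p|^2-|w|^2\bigr).$$
If $w\notin\operatorname{conv}P(c)$, there is a vector $\nu$ with $\langle\nu,w-p\rangle>0$ for all $p$ near $P(c)$. Then $\Phi(c+t\nu)>\Phi(c)$ for small $t>0$, which is impossible. So the sets $\operatorname{conv}P(c)\setminus P(c)$ cover $\Omega$. Each lies in $D(c,d(c))\subset\Omega$.

Suppose $P(c)$ has at least two points, and fix $p_0\in P(c)$. Partition $\operatorname{conv}P(c)\setminus P(c)$ into:

- the segments $(p_0,p)$, for $p\in P(c)\setminus\{p_0\}$;
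- the segments $(p,q)$ joining the ends of a complementary arc of $P(c)$ in its circle;
- the triangles $p_0pq$, for those arcs with $p_0\notin\{p,q\}$.

By Theorem 2, $\Omega$ is not a disc, so a complementary arc exists. If $P(c)$ has at least three points, we choose $p_0$ different from the ends of that arc. This gives property 3.

Finally, let $c\ne c'$. The nonconstant affine function
$$h(w)=|w-c|^2-d(c)^2-|w-c'|^2+d(c')^2$$
is at most $0$ on $P(c)$ and at least $0$ on $P(c')$. If a face belonging to $c$ meets a face belonging to $c'$, both must lie on the line $h=0$. This line meets the two circles in the same points, so the faces coincide. ∎

**Lemma 8.** Let $e=(-a,a)\subset\mathbb R$ be an edge that is not a side of a triangular face above it. For every $\varepsilon>0$ there is $t>0$ such that all vertices of all faces meeting $[0,it]$ lie within $\varepsilon$ of $\{-a,a\}$.

*Proof.* Otherwise there are faces $\sigma_n\ni it_n$, with $t_n\downarrow0$, each having a vertex at distance at least $\varepsilon$ from $\{-a,a\}$. Along a subsequence, their vertices converge to points of some $P(c)$ whose convex hull contains $0$.

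Each $\sigma_n$ is weakly separated from $e$ by a line. That line separates $it_n$ from $\pm a$, so the half-planes containing $\sigma_n$ converge to the closed upper half-plane. The limit vertices therefore lie in this half-plane.

Since $0\notin E$, two limit vertices are real and of opposite signs. The open segment between them lies in $\Omega$, so they are $\pm a$. There is a third limit vertex, and it is not real, because all three lie on a circle.

Thus $\sigma_n$ converges to a nondegenerate triangle above $e$. For large $n$ these faces overlap, so they all equal that triangle. This contradicts the hypothesis. ∎

Now lift all faces by $f$. The lifts partition $\mathbb D$, and we keep the same names for them. Their closures in $\mathbb D$ are simplices. Lengths, angles and affine functions always refer to the flat coordinate $f$.

We use a standard fact about normal functions [P2, §9.1]. If a nonconstant normal function has a limit along a path tending to $\mathbb T$, then the path ends at a single point, and the limit is the angular limit there. By (1), $f$ is a Bloch function, hence normal. So every edge is a crosscut of $\mathbb D$ with two distinct endpoints.

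**Lemma 9.** Some face is a triangle.

*Proof.* Otherwise every $P(c)$ has at most two points, and every point lies on an edge. This edge depends continuously on the point, since limits of vertex pairs again lie in a set $P(c)$.

Take a short segment $\tau\subset\mathbb D$ transverse to all edges that meet it. Let $e,e'$ be the edges through its ends, and let $Z$ be the domain between them. By continuity and transversality, the points of $Z$ whose edge meets $\tau$ form a nonempty open and closed subset of $Z$. So every edge in $Z$ meets $\tau$. These edges have pairwise disjoint images, so $f$ is injective on $Z$.

The edges $e,e'$ have different pairs of vertices, hence different pairs of endpoints on $\mathbb T$. So $Z$ borders on an arc of $\mathbb T$. By Theorem 2, it contains infinitely many zeros of $f$, a contradiction. ∎

## 5. Construction of a flex

A *half-surface* is an edge $e$ together with one component of $\mathbb D\setminus e$. It is a union of faces. The complement of a triangle consists of three disjoint half-surfaces.

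A field on such a region is a function that is Lipschitz for the flat path metric of the region. Admissibility refers to the faces in the region. Fields that agree on a common edge can be glued, and the Lipschitz constant of the result is the larger of the two.

A field $\beta+i\omega f$, with $\beta\in\mathbb C$ and $\omega\in\mathbb R$, is called *rigid*. The zero field is admissible. Admissibility is preserved by real multiples and by adding a rigid field. The last assertion follows from
$$f+s(\xi+\beta+i\omega f)=(1+is\omega)(f+s\xi)+s\beta-is^2\omega\xi,$$
since $\xi$ oscillates by at most $2K$ on each face. The new admissibility constants do not depend on $\beta$.

An affine field on an edge has the form $\beta+\alpha f$. We call $\operatorname{Re}\alpha$ its *rate*; this is the logarithmic derivative of the length of the edge. The rate is zero exactly when the field is rigid.

For an edge $e$, define $\theta(e)\in(0,\pi/2]$ by $|e|=2\sin\theta(e)$. Consider the rhombus with diagonal $e$ whose sides make the angle $\theta(e)/3$ with $e$. The edge is a chord of a disc in $\Omega$ of radius at most $1$. So this closed rhombus lies in $\Omega$, apart from the two vertices of $e$. This gives the following device.

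**Correction.** A Lipschitz function on $e$ that vanishes at both ends extends to a field on $\mathbb D$ that vanishes at every vertex of every face.

Indeed, prescribe the value zero on the boundary of the lifted rhombus. Take a Lipschitz extension inside, and extend by zero outside. The result is bounded by a constant multiple of $d\circ f$.

**Lemma 10.** Let $H$ be a half-surface bounded by an edge $e$ with $|e|<2$. Every affine field on $e$ extends to an admissible field on $H$.

*Proof.* It suffices to construct one admissible field on $H$ that is affine on $e$ with nonzero rate. We can then scale it and add a rigid field.

**Case 1: no triangle in $H$ has $e$ as a side.** Choose coordinates so that $e=(-a,a)$, where $a<1$, and $H$ lies locally above $e$. Apply Lemma 8 with a small $\varepsilon<\min(a,1-a)$.

After decreasing $t$, we may assume that $it$ lies on an edge $e'\ne e$. Indeed, if $it$ lies in a triangle, the vertical segment leaves that triangle before reaching $0$. Write $e'=(p',q')$, with $p'$ near $-a$ and $q'$ near $a$. By symmetry, assume $q'\ne a$.

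Then $q'$ is not real. Otherwise $q'>a$, and for small $\varepsilon$ the point $a\in E$ would lie inside the rhombus around $e'$.

Lift $[0,it]$ to a segment $\tau\subset H$, and lift $e'$ through its upper end. The region between $e$ and $e'$ is divided by $\tau$ into a left part $Z_-$ and a right part $Z_+$. Put $r=\frac12\min_\tau d\circ f$, and define
$$
\xi=0\ \text{ on }Z_-,\qquad \xi=i(f-q')\min\{1,\operatorname{dist}(\cdot,\tau)/r\}\ \text{ on }Z_+.
$$
This function is Lipschitz, since $f$ is bounded where the cutoff varies. It vanishes at both ends of $e'$.

Correct it so that it vanishes on $e'$, and extend it by zero beyond $e'$. Then correct it so that it is affine on $e$. These corrections change no vertex values. The rate on $e$ is
$$\operatorname{Re}\frac{i(a-q')}{2a}=\frac{\operatorname{Im}q'}{2a}\ne0.$$

A face meeting $\tau$ has $\rho_s\le a+\varepsilon+2K|s|<1$ for small $s$. Every other face lies in $Z_-$, in $Z_+$, or beyond $e'$. Its vertex values are those of one of the rigid fields $0$ and $i(f-q')$. So $\xi$ is admissible.

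**Case 2: the triangle $T\subset H$ on $e$ fits in a disc of radius less than $1$.** The side lengths of a nondegenerate triangle can be varied independently. Take an affine field on $T$ with rate $1$ on $e$ and rate $0$ on the other two sides. Extend it by rigid fields beyond those sides. The result is admissible.

**Case 3: the triangle $T\subset H$ on $e$ fits in no disc of radius less than $1$.** Call such a triangle *tight*. It has circumradius $1$ and no obtuse angle. So its angles are the numbers $\theta(\cdot)$ of the opposite sides. We propagate the deformation along a chain of tight triangles, in the manner of the train-track deformations of isoradial graphs [KS].

Put $e_0=e$, $H_0=H$ and $T_0=T$. Given a tight triangle $T_n\subset H_n$ on $e_n$, let $e_{n+1}$ be a longest of its other two sides, and let $k_n$ be the remaining side. Let $H_{n+1}$ be the half-surface beyond $e_{n+1}$. Continue as long as the new half-surface has a tight triangle on its bounding edge. With $\theta_n=\theta(e_n)$, we have
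$$
\theta_{n+1}\ge(\pi-\theta_n)/2\ge\pi/4. \tag{7}
$$

On $T_n$, take the affine field that vanishes on $k_n$ and moves the opposite vertex with speed $2$, tangentially to the circumcircle. Then $\rho_s(T_n)\le\sqrt{1+4s^2}$. The altitude to $k_n$ is $2\sin\theta_n\sin\theta_{n+1}$. By (7), the Lipschitz constants of these fields are uniformly bounded.

By the inscribed angle theorem, $e_n$ and $e_{n+1}$ rotate with the same angular velocity, equal to $1$ or $-1$. Choose the direction of motion so that $\theta_n$ and $\theta_{n+1}$ have derivatives $(-1)^n$ and $(-1)^{n+1}$. After subtracting the common rotation, the field is
$$
(-1)^j\cot\theta_j\cdot f+\text{constant}\qquad\text{on }e_j,\quad j=n,n+1. \tag{8}
$$
So these fields glue together after adding constants. On $k_n$ the field is rigid with $|\omega|=1$, and we extend it rigidly beyond $k_n$. All Lipschitz and admissibility constants so far are independent of $n$.

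Suppose the chain stops at $e_n$. If $|e_n|<2$, extend the field to $H_n$ by Case 1 or Case 2. If $|e_n|=2$, then (8) is constant on $e_n$, and we extend by that constant.

Suppose the chain is infinite. Let $\xi_n$ be the field already constructed on $H\setminus H_n$, extended to $H_n$ by formula (8) with $j=n$. These fields are uniformly Lipschitz and agree on $e$. Pass to a subsequence along which $\theta_n$ tends to $\theta_*:=\limsup\theta_n$ and $\xi_n$ converges to a field $\xi$. This field is admissible for the faces outside $H_\infty=\bigcap H_n$. There are two possibilities.

- If $\theta_*=\pi/2$, then $\xi$ is constant on $H_\infty$, so it is admissible there too.
- If $\theta_*<\pi/2$, then the angles of the triangles $T_n$ are bounded below, and so are their areas. In this case $H_\infty$ is empty. Otherwise a compact path from $e$ to $H_\infty$ would meet the closure of every $T_n$. A fixed compact neighbourhood of the path would then contain infinitely many disjoint pieces of these triangles, with areas bounded below, which is impossible.

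In every case we obtain an admissible field on $H$ with rate $\cot\theta_0\ne0$ on $e$. ∎

**Proof of Theorem 1.** By Lemma 9 there is a triangle $T$. Choose a side $e$ of $T$, and let $p$ be the opposite vertex. Put $\xi=0$ on the half-surface beyond $e$. On $T$, let $\xi$ be the affine field that vanishes on $e$ and whose value at $p$ is a unit tangent vector to the circumcircle. Then $\rho_s(T)\le\sqrt{1+s^2}$.

Extend $\xi$ across the other two sides of $T$. For a side of length less than $2$, use Lemma 10. A side of length $2$ is a diameter of the circumcircle, so its rate is zero and we extend rigidly.

We obtain an admissible field on $\mathbb D$. By Lemma 4 it is a flex. It vanishes near an arc of $\mathbb T$, because $e$ is a crosscut with distinct endpoints.

Since $f\in\mathcal F_\infty$, $b(f)\le1$ and $|f'(0)|=1/L$, we have $B_\infty\le L$. Suppose that equality holds. The function $(1-|z|^2)|f'(z)|$ is invariant under the covering group, so it equals $1/B_\infty$ on $f^{-1}(0)$. By Theorem 2, Proposition 5 applies with $m=\infty$. It gives
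$$|\xi(z)|\le2K(1-|z|^2)|f'(z)|=\frac{4K}{\lambda_\Omega(f(z))},$$
where $\lambda_\Omega$ is the hyperbolic density of $\Omega$.

Let $f(z)\to p$ with $z\in T$. The left side tends to $1$. The right side tends to $0$: for any other point $q\in E$ we have $\lambda_\Omega\ge\lambda_{\mathbb C\setminus\{p,q\}}$, and this density tends to infinity at $p$. This contradiction proves that $B_\infty<L$. ∎
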